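# The diagonal property characterizes flag manifolds of type A

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Koppelman formulas of Berndtsson and of Götmark–Samuelsson–Seppänen require the diagonal of $X\times X$ to be cut out by a section of a vector bundle of rank $\dim X$. In 1996 Fulton and Pragacz asked which flag manifolds have this property. We prove that a rational homogeneous manifold has it if and only if it is a product of flag manifolds of type A. The main tool is a new obstruction, valid on every complex manifold: such a section forces the Lie bracket given by the Atiyah class to come from a pre-Lie product. We also decide the property for complete intersections of dimension at least three and for Fano manifolds of Picard number one and dimension at most four. Finally, we prove the conjecture of Pragacz, Srinivas and Pati that it fails for some smooth affine threefold.

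## 1. Introduction

All manifolds are connected and all varieties are over $\mathbb C$. A complex manifold $X$ of dimension $n$ has the **diagonal property (D)** if there are a holomorphic vector bundle $E$ of rank $n$ on $X\times X$ and a holomorphic section $s$, transverse to the zero section, whose zero set is the diagonal $\Delta$. We also use two weaker properties.

- $(\mathrm D_{\rm loc})$: the pair $(E,s)$ exists on some open neighbourhood of $\Delta$.
- $(\mathrm D_{\rm top})$: the pair exists on $X\times X$, with $E$ a smooth complex vector bundle and $s$ smooth.

The section $s$ is the global substitute for $\zeta-z$ in the Cauchy kernel. It is the hypothesis of Berndtsson's construction of Cauchy–Leray and Koppelman kernels [Be], and of its weighted version [Gö]. Götmark, Samuelsson and Seppänen [GSS] carried out this construction on Grassmannians, with a view to an explicit Bott–Borel–Weil theory. Samuelsson and Seppänen [SS] extended it to $SL_N/P$. Extending it to other groups requires an answer to the question that Fulton and Pragacz raised in 1996 in connection with Schubert polynomials (see [PSP, §1] and [KP, §1]):

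> Do the flag manifolds of other groups have (D)?

### Previous results

The manifolds $SL_N/P$ have (D), by Fulton [Fu]; see also [KP]. In the negative direction:

- Pragacz, Srinivas and Pati [PSP] showed that (D) fails for quadrics of odd dimension at least 3.
- Kaji and Pragacz [KP] showed that it fails for $G/B$ when $G$ is not of type A or C.
- Kaji [Kj] showed that it fails for all $G/P$ of exceptional type, for many $G/P$ of types B and D, and for the Lagrangian Grassmannians $LG(m,2m)$ with $m\equiv2\pmod 4$.

In all these cases $(\mathrm D_{\rm top})$ already fails. Types B, C and D remained open in general. Topology cannot settle type C, because $Sp_{2m}/B$ does have $(\mathrm D_{\rm top})$ [Kj].

The paper [PSP] also shows that a projective manifold with (D), whose Picard group is generated by an effective ample divisor, is Fano of index at least 2. It leaves cubic threefolds open, conjectures that (D) fails for some smooth affine threefold, and asks whether it can fail for Stein manifolds.

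### New results

**Theorem A.** *For a rational homogeneous manifold $X$, the following are equivalent.*

1. *$X$ has (D).*
2. *$X\times M$ has (D) for some compact complex manifold $M$.*
3. *$X$ is isomorphic to a product of manifolds $SL_N/P$.*

*More precisely, let $X=G/P$ with $G$ simple and $P\ne G$, and let $M$ be a compact complex manifold.*

- *(a) If $G=Sp_{2m}$ and $X\ne\mathbb P^{2m-1}$, then $X\times M$ does not have $(\mathrm D_{\rm loc})$.*
- *(b) If $G$ is not of type A or C, then $X\times M$ does not have $(\mathrm D_{\rm top})$.*

Here $B_2=C_2$ and $D_3=A_3$. Theorem A answers the question of Fulton and Pragacz over $\mathbb C$. It also determines exactly the flag manifolds to which the construction of [Be, Gö, GSS] applies. It does not exclude integral formulas of other kinds, such as those built from a projective embedding in [An].

Part (a) rests on the following obstruction. Kapranov [Kp] showed that the Atiyah class $\alpha\in H^1(X,\mathcal Hom(S^2T,T))$ is a Lie bracket on the shifted tangent bundle $T[-1]$.

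**Theorem B.** *If a complex manifold $X$ has $(\mathrm D_{\rm loc})$, there is a class $a\in H^1(X,\mathcal Hom(T\otimes T,T))$ such that*

$$a(u,v)+a(v,u)=\alpha(u,v),\tag{1}$$

*and such that the following class in $H^2(X,\mathcal Hom(T^{\otimes3},T))$ vanishes:*

$$J_a(u,v,w)=a(u,a(v,w))+a(v,a(u,w))+a(a(u,v),w)+a(a(v,u),w).\tag{2}$$

We call $a$ **admissible** if it satisfies (1), and **pre-Lie** if also $J_a=0$. Taking the shift into account, these conditions say that $a$ is a left-symmetric product on $T[-1]$ with commutator $\alpha$. A related refinement of $\alpha$, by an associative product, appears for noncommutative thickenings in [Kp, §4.7].

Our methods also apply to manifolds that are not homogeneous.

**Theorem C.** *Suppose that $X$ is one of the following:*

1. *a rational homogeneous manifold of Picard number one;*
2. *a smooth complete intersection of dimension at least 3 in projective space;*
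3. *a Fano manifold of Picard number one and dimension at most 4.*

*Then $X$ has (D) if and only if it is a Grassmannian $Gr(k,N)$.*

In particular, no smooth cubic threefold has (D), and the quadric of dimension $n\ge1$ has (D) exactly for $n=1,2,4$.

**Theorem D.** *For every $n\ge3$, the smooth affine variety*
$$\{z_0^3+z_1^2+\dots+z_n^2=1\}\subset\mathbb C^{n+1}$$
*does not have $(\mathrm D_{\rm top})$. Hence (D) fails for it, both as an algebraic variety and as a Stein manifold.*

## 2. The obstruction

### Conventions

We write a class in $H^q(X,\mathcal Hom(T^{\otimes k},V))$ as a function of $k$ vector arguments, and compose classes by cup product. In Dolbeault terms, the $(0,q)$-forms are wedged in the order in which the classes are written. Thus, for classes of degree one,
$$t(u)t(v)=-t(v)t(u),\qquad a(u,t(v)w)=-t(v)\,a(u,w).$$
For a holomorphic map $f:X\to Y$ and a class $c$ on $Y$, the class $f^*c$ is obtained by pulling back and inserting $df$ in every argument.

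Let $V$ be a holomorphic bundle with a smooth connection of type $(1,0)$, written $\nabla=\partial+\Gamma$ in holomorphic frames. The form $F=\bar\partial\Gamma$ represents the Atiyah class of $V$ in $H^1(\Omega\otimes\mathcal End\,V)$. For a local holomorphic vector field $u$ and a $V$-valued $(0,q)$-form $\phi$,

$$\bar\partial\nabla_u\phi-\nabla_u\bar\partial\phi=F(u)\phi.\tag{3}$$

On $T$ we use a torsion-free connection. Its form $F$ is then symmetric and represents $\alpha$, and we denote it by $\alpha$ too.

By (3), $F\phi$ is exact whenever $\phi$ is closed. Apply this to the bundle $\Omega\otimes\mathcal End\,V$ with $\phi=F$, and to $\Omega$ with $\phi$ representing a class $t\in H^1(\Omega)$. We obtain the following identities in cohomology (cf. [Kp]):

$$F(u)F(v)+F(v)F(u)+F(\alpha(u,v))=0,\qquad t(\alpha(u,v))=0.\tag{4}$$

For every holomorphic map $f:X\to Y$ we also have

$$df\circ\alpha_X=f^*\alpha_Y,\tag{5}$$

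since the two representatives differ by $\bar\partial(\nabla df)$.

### Proof of Theorem B

Choose a $(1,0)$-connection on $E$, with Atiyah form $F$. Give $T_{X\times X}$ the product of torsion-free connections. Regard tangent vectors $u,v$ of $X$ as tangent to the second factor.

Along $\Delta$, the map $v\mapsto\nabla_vs$ is the intrinsic derivative of $s$. It is therefore a holomorphic isomorphism $T\cong E|_\Delta$. Using this isomorphism, put
$$a(u,v)=F(u)v\big|_\Delta .$$
Since $\bar\partial s=0$, two applications of (3) give
$$(\bar\partial\nabla^2s)(u,v)=F(u)\nabla_vs+F(v)\nabla_us-\nabla_{\alpha(u,v)}s+(\nabla_uF)(v)\,s .$$
Pull back to $\Delta$, where $s=0$. This shows that $a(u,v)+a(v,u)-\alpha(u,v)$ is exact, which is (1).

Next take the first identity of (4) for $E$, with both arguments tangent to the second factor, and pull it back to $\Delta$. It reads
$$a(u,a(v,w))+a(v,a(u,w))+a(\alpha(u,v),w)=0 .$$
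By (1), this is $J_a=0$. ∎

### Functoriality

For a bundle map $\phi:T\to V$ and classes $t\in H^1(\Omega)$ and $\gamma\in H^2(\Omega^2)$, set
$$(t\wedge\phi)(u,v)=t(u)\phi(v)-t(v)\phi(u),$$
$$(\gamma\cdot\phi)(u,v,w)=\gamma(v,w)\phi(u)+\gamma(u,w)\phi(v).$$

**Lemma 1.** *Let $f:X\to Y$ be holomorphic, and let $a$ and $c$ be admissible classes on $X$ and $Y$. Suppose that $df\circ a=f^*c+t\wedge df$ with $t\in H^1(X,\Omega_X)$. Then*
$$df\circ J_a=f^*J_c-\gamma\cdot df,$$
*where $\gamma(u,v)=t(a(u,v))+t(u)t(v)$ defines a class in $H^2(X,\Omega_X^2)$.*

*Proof.* The class $\gamma$ is skew by (1) and (4). Write $\bar u=df(u)$. Substituting the hypothesis twice gives

$$\begin{aligned}
df\,a(u,a(v,w))={}&c(\bar u,c(\bar v,\bar w))-t(v)c(\bar u,\bar w)+t(w)c(\bar u,\bar v)+t(u)c(\bar v,\bar w)\\
&+t(u)t(v)\bar w-t(u)t(w)\bar v-t(a(v,w))\bar u,\\[2pt]
df\,a(a(u,v),w)={}&c(c(\bar u,\bar v),\bar w)+t(v)c(\bar u,\bar w)-t(w)c(\bar u,\bar v)-t(u)c(\bar v,\bar w)\\
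&+t(a(u,v))\bar w-t(w)t(u)\bar v+t(w)t(v)\bar u .
\end{aligned}$$

The sum is
$$c(\bar u,c(\bar v,\bar w))+c(c(\bar u,\bar v),\bar w)+\gamma(u,v)\bar w-\gamma(v,w)\bar u .$$
Adding the same expression with $u$ and $v$ exchanged gives the result. ∎

**Lemma 2.** *Let $i:Y\hookrightarrow X$ be a submanifold with $T_X|_Y=T_Y\oplus N$ and $H^1(Y,\Omega_Y^2\otimes N)=0$. If $X$ has a pre-Lie class, so does $Y$.*

*Proof.* Let $a$ be a pre-Lie class on $X$, and consider the $N$-component of $i^*a$. Its symmetric part vanishes by (5), and its skew part vanishes by hypothesis. So $i^*a=di\circ c$ for a class $c$ on $Y$, which is admissible by (5).

Lemma 1 with $t=0$ gives $di\circ J_c=i^*J_a=0$. Since $di$ is split injective, $J_c=0$. ∎

**Lemma 3.** *On a compact surface, let $\phi$ be a holomorphic endomorphism of $T$ with nonzero trace. If $\gamma\cdot\phi=0$, then $\gamma=0$.*

*Proof.* The trace of $\gamma\cdot\phi$ in the variable $u$ is $(\operatorname{tr}\phi)\gamma(v,w)+\gamma(\phi v,w)$. In dimension two its skew part is $\frac32(\operatorname{tr}\phi)\gamma$. ∎

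## 3. The group $Sp_4$

In this section $G=Sp_4$ and $Y=LG(2,4)$, with tautological bundle $U$. Let
$$\pi:Z=G/B=\mathbb P(U)\longrightarrow Y .$$
The manifold $Y$ is the quadric in $\mathbb P(W)$, where $W=\mathbb C^5$, and $G$ acts on it through $SO(W)$. The manifold $Z$ parametrizes pairs consisting of a point of $Y$ and a line in $Y$ through it. Let $h\in H^1(Y,\Omega_Y)$ be the hyperplane class.

We shall prove that neither $Y$ nor $Z$ has a pre-Lie class.

### Cohomological preliminaries

The positive roots are $(1,-1),(0,2),(1,1),(2,0)$, and $\rho=(2,1)$. We choose signs so that these roots are the weights of $T_Z$. By Bott's theorem [Bt], an irreducible homogeneous bundle on $Y$ or $Z$ with highest weight $\lambda$ has $H^1\neq0$ exactly when $\lambda+\rho=(p,q)$ satisfies

$$q>p>0\qquad\text{or}\qquad p>-q>0.\tag{6}$$

On $Y$, put $\mathcal E(p,q)=S^{p-q}U^*\otimes\mathcal O(q)$. Then $T_Y=\mathcal E(2,0)$ and $\Omega_Y^2=T_Y(-3)=\mathcal E(-1,-3)$. Hence
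$$\Omega_Y^2\otimes T_Y=\mathcal E(1,-3)\oplus\mathcal E(0,-2)\oplus\mathcal E(-1,-1),$$
where the middle summand is $\Omega_Y\wedge\mathrm{id}$. Bott's theorem gives

$$H^1(Y,\Omega_Y^2\otimes T_Y)=W\oplus\mathbb C\,(h\wedge\mathrm{id}),\qquad H^1(Y,\Omega_Y^2\otimes T_Y(-1))=0.\tag{7}$$

It also gives $H^0(\mathcal End\,T_Y)=\mathbb C$ and $H^0(T_Y)=\mathfrak g$. We write $b_x$ for the class in (7) corresponding to $x\in W$.

For $y\in W$ with $\langle y,y\rangle=1$, let
$$\Sigma=\Sigma_y=Y\cap\mathbb P(y^\perp)\cong\mathbb P^1\times\mathbb P^1 .$$
Let $\iota\in SO(W)$ fix $y$ and act by $-1$ on $y^\perp$. It fixes $\Sigma$ pointwise, and its eigenbundles give a splitting $T_Y|_\Sigma=T_\Sigma\oplus N$ with $N=\mathcal O(1,1)$.

We have $H^1(\Omega_\Sigma^2\otimes N)=H^1(\mathcal O(-1,-1))=0$. Moreover, $\tau\mapsto\tau\wedge\mathrm{id}$ is an isomorphism $\Omega_\Sigma\to\Omega_\Sigma^2\otimes T_\Sigma$. So the pullback of $b_x$ to $\Sigma$ equals $\tau_\Sigma(x)\wedge\mathrm{id}$ for a unique class $\tau_\Sigma(x)\in H^1(\Sigma,\Omega_\Sigma)$.

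**Lemma 4.** *There is a constant $\kappa\ne0$ such that $\int_{\Sigma_y}\tau_{\Sigma_y}(x)^2=\kappa\langle x,y\rangle^2$ for all $x\in W$ and all unit vectors $y$.*

*Proof.* The connected group $SO(y^\perp)$ acts trivially on $H^1(\Omega_\Sigma)$. By equivariance, $\tau_\Sigma(x)=\langle x,y\rangle\tau_\Sigma(y)$.

An element of $SO(W)$ sending $y$ to $-y$ has determinant $-1$ on $y^\perp$, so it exchanges the two rulings of $\Sigma$. It also negates $\tau_\Sigma(y)$. Thus $\tau_\Sigma(y)$ is a multiple of the difference of the two ruling classes, and this difference has square $-2$. Since $SO(W)$ is transitive on unit vectors, it remains to show that $\tau_\Sigma(y)\ne0$.

By the second formula in (7), the restriction of $b_y$ to $H^1(\Sigma,(\Omega_Y^2\otimes T_Y)|_\Sigma)$ is nonzero. It is $\iota$-invariant, so it lies in
$$H^1(\Omega_\Sigma^2\otimes T_\Sigma)\ \oplus\ H^1(\Omega_\Sigma\otimes N^*\otimes N).$$
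The contraction $\Omega_Y^2\otimes T_Y\to\Omega_Y$ maps each of these two bundles isomorphically onto $\Omega_\Sigma$. It also kills $b_y$, because $H^1(Y,\Omega_Y)$ is a trivial $G$-module. Hence both components of the restriction are nonzero. The first one is $\tau_\Sigma(y)\wedge\mathrm{id}$. ∎

### The key computation

**Proposition 5.** *There is no pair consisting of an admissible class $c$ on $Y$ and a class $\gamma\in H^2(Z,\Omega_Z^2)$ such that*

$$\pi^*J_c=\gamma\cdot d\pi\qquad\text{in }H^2(Z,\Omega_Z^{\otimes3}\otimes\pi^*T_Y).\tag{8}$$

*Proof.* Suppose there is such a pair. By (7), $c=\frac12\alpha_Y+b_x+\beta\,h\wedge\mathrm{id}$ for some $x\in W$ and $\beta\in\mathbb C$. By Lemma 1 for the identity map of $Y$, deleting the last term only changes $\gamma$. So we may assume $\beta=0$.

**Step 1: $x=0$.** Let $\Sigma=\Sigma_y$ and $\tau=\tau_\Sigma(x)$. The class $c$ restricts to the admissible class $c'=\frac12\alpha_\Sigma+\tau\wedge\mathrm{id}$ on $\Sigma$.

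We have $J_{\alpha_\Sigma/2}=0$. Indeed, $\alpha_\Sigma$ is the direct sum of the Atiyah classes of the two factors $\mathbb P^1$, and coherent $H^2$ vanishes on a curve. Also, by (4),
$$\tau(c'(u,v))+\tau(u)\tau(v)=-\tau(u)\tau(v).$$
Lemma 1 therefore gives $J_{c'}=\gamma'\cdot\mathrm{id}$, where $\gamma'(u,v)=\tau(u)\tau(v)$.

A ruling of $\Sigma$ defines a lift $\sigma:\Sigma\to Z$ of the inclusion $\Sigma\subset Y$. Pull (8) back by $\sigma$ and project to $T_\Sigma$. By Lemma 1 for the inclusion, we get $J_{c'}=\sigma^*\gamma\cdot\mathrm{id}$. Lemma 3 now gives $\sigma^*\gamma=\gamma'$. By Lemma 4,

$$\int_{\sigma(\Sigma_y)}\gamma=\kappa'\langle x,y\rangle^2\tag{9}$$

for a constant $\kappa'\neq0$.

Translate the surface $\sigma(\Sigma_y)$ by the connected group $G$. The left side of (9) does not change, while $y$ runs through all unit vectors. This forces $x=0$. Thus $c=\frac12\alpha_Y$, and $\int_{\sigma(\Sigma)}\gamma=0$.

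**Step 2: $\gamma=0$.** Write the symplectic space $\mathbb C^4$ as the tensor product of a symplectic plane and an orthogonal plane. The Lagrangian subspaces $\ell\otimes\mathbb C^2$, for $\ell\in\mathbb P^1$, form a smooth rational curve $C\subset Y$.

We have $U|_C=\mathcal O(-1)^2$ and $T_Y|_C=\mathcal O(2)^3$. So $T_C$ is a direct summand of $T_Y|_C$, and $\Pi=\pi^{-1}(C)$ is the product $C\times\mathbb P^1$.

Pull (8) back to $\Pi$. The left side becomes zero, since it comes from $H^2$ of the curve $C$. Project the values to $T_C\subset T_\Pi$. We obtain $\gamma|_\Pi\cdot\phi=0$, where $\phi$ is the projector of $T_\Pi$ onto $T_C$. By Lemma 3, $\int_\Pi\gamma=0$.

The classes of $\sigma(\Sigma)$ and $\Pi$ are linearly independent, since $\pi_*[\sigma(\Sigma)]\ne0$, whereas $[\Pi]\ne0$ and $\pi_*[\Pi]=0$. As $b_4(Z)=2$, they span $H_4(Z,\mathbb C)$. Hence $\gamma=0$, and $\pi^*J_{\alpha_Y/2}=0$.

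**Step 3: $J_{\alpha_Y/2}=0$.** This class is $G$-invariant. So it suffices to prove that
$$\pi^*:H^2(Y,\Omega_Y^{\otimes3}\otimes T_Y)^G\longrightarrow H^2(Z,\Omega_Z^{\otimes3}\otimes\pi^*T_Y)^G$$
is injective. Consider the subbundles
$$\mathcal V_j=\Omega_Z^{\otimes j}\otimes\pi^*(\Omega_Y^{\otimes(3-j)}\otimes T_Y),\qquad \mathcal V_0\subset\mathcal V_1\subset\mathcal V_2\subset\mathcal V_3 .$$
We have $H^2(Z,\mathcal V_0)=H^2(Y,\Omega_Y^{\otimes3}\otimes T_Y)$, and taking $G$-invariants is exact. It is therefore enough to show that $H^1(Z,\mathcal V_{j+1}/\mathcal V_j)^G=0$ for $j=0,1,2$.

Put $\mathcal W_j=\Omega_Y^{\otimes(2-j)}\otimes T_Y$, so that $\mathcal V_{j+1}/\mathcal V_j=\Omega_Z^{\otimes j}\otimes\omega_{Z/Y}\otimes\pi^*\mathcal W_j$. On a fibre $L\cong\mathbb P^1$ of $\pi$ we have $T_Z|_L=\mathcal O(2)\oplus\mathcal O^3$. The Leray spectral sequence and relative duality give
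$$H^1(Z,\mathcal V_{j+1}/\mathcal V_j)=\operatorname{Hom}_Y\big(\pi_*(T_Z^{\otimes j}),\mathcal W_j\big).$$

The map $\mathfrak g\to H^0(L,T_Z|_L)$ is onto, because $G$ is transitive on $Y$ and the stabilizer of $L$ induces all of $PGL_2$ on $L$. Multiplication of sections of globally generated bundles on $\mathbb P^1$ is surjective. Hence $\mathfrak g^{\otimes j}$ generates $\pi_*(T_Z^{\otimes j})$, and
$$H^1(Z,\mathcal V_{j+1}/\mathcal V_j)^G\subset\operatorname{Hom}_G\big(\mathfrak g^{\otimes j},H^0(Y,\mathcal W_j)\big).$$

Fix $o\in Y$, and let $\zeta$ span the centre of a Levi subalgebra $\mathfrak{gl}_2$ of its stabilizer. Then $\zeta$ acts on $T_oY$ by a nonzero scalar, and its vector field on $Z$ vanishes along $\pi^{-1}(o)$.

- For $j=0$, the element $\zeta$ acts on the fibre of $\mathcal W_0$ at $o$ by a nonzero scalar. So $\mathcal W_0$ has no nonzero invariant section.
- For $j=1$, we have $\operatorname{Hom}_G(\mathfrak g,\mathbb C)=0$.
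- For $j=2$, the space $\operatorname{Hom}_G(\mathfrak g\otimes\mathfrak g,\mathfrak g)$ is spanned by the Lie bracket, since $\mathfrak g=\mathfrak{sp}_4$. The bracket is not induced by a bundle map $\pi_*(T_Z^{\otimes2})\to T_Y$. Indeed, the section $\zeta\otimes\eta$ of $\pi_*(T_Z^{\otimes2})$ vanishes at $o$ for every $\eta\in\mathfrak g$, whereas $[\zeta,\eta](o)\ne0$ for some $\eta$.

This proves the injectivity.

**Step 4: the contradiction.** By (4) for $V=T_Y$,
$$4J_{\alpha/2}(u,v,w)=\alpha(\alpha(u,v),w)=\alpha(w,\alpha(v,u)).$$
The trace in $u$ is $\operatorname{tr}(\alpha(w)\alpha(v))$, which is a nonzero multiple of $\mathrm{ch}_2(T_Y)$. But $\mathrm{ch}(T_Y)=5e^h-1-e^{2h}$, so $\mathrm{ch}_2(T_Y)=h^2/2\ne0$. This contradicts Step 3. ∎

**Corollary 6.** *Neither $Y$ nor $Z$ has a pre-Lie class.*

*Proof.* A pre-Lie class on $Y$ would satisfy (8) with $\gamma=0$.

Suppose that $a$ is a pre-Lie class on $Z$. By (5), the class $d\pi\circ a-\frac12\pi^*\alpha_Y$ lies in $H^1(Z,\Omega_Z^2\otimes\pi^*T_Y)$. The sequence
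$$0\to\pi^*\Omega_Y^2\to\Omega_Z^2\to\omega_{Z/Y}\otimes\pi^*\Omega_Y\to0$$
gives an exact sequence
$$H^1(Y,\Omega_Y^2\otimes T_Y)\to H^1(Z,\Omega_Z^2\otimes\pi^*T_Y)\to H^0(Y,\mathcal End\,T_Y)=\mathbb C .$$
If $t\in H^1(Z,\Omega_Z)$ has nonzero degree on the fibres of $\pi$, then $t\wedge d\pi$ has nonzero image in $\mathbb C$. Therefore $d\pi\circ a=\pi^*c+t\wedge d\pi$ for some admissible class $c$ on $Y$ and some $t$. Lemma 1 now gives (8), which is impossible. ∎

## 4. Proof of Theorem A

### Part (a)

Let $e_1,\dots,e_m,e_1^*,\dots,e_m^*$ be a symplectic basis of $\mathbb C^{2m}$. The manifold $X$ parametrizes isotropic flags of dimensions $d_1<\dots<d_r$. Since $X\ne\mathbb P^{2m-1}$, we have $d_r\ge2$.

Put $V_4=\langle e_1,e_2,e_1^*,e_2^*\rangle$ and $V'=V_4^\perp$. Let $X_0$ be the $Sp(V_4)$-orbit of the flag with members $\langle e_1,\dots,e_{d_i}\rangle$. In the notation of Section 3, $X_0\cong Z$ if $d_1=1$, and $X_0\cong Y$ otherwise. Embed $X_0$ in $X\times M$ by choosing a point of $M$.

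The diagonal torus $S$ of $Sp(V')$ fixes $X_0$ pointwise. Consider the $S$-equivariant surjection $\mathfrak{sp}_{2m}\otimes\mathcal O_{X_0}\to T_X|_{X_0}$, where
$$\mathfrak{sp}_{2m}=\mathfrak{sp}(V_4)\oplus(V_4\otimes V')\oplus\mathfrak{sp}(V').$$
The zero weight space of $S$ is $\mathfrak{sp}(V_4)\oplus\operatorname{Lie}S$, and its image is $T_{X_0}$. Hence
$$T_{X\times M}|_{X_0}=T_{X_0}\oplus N,$$
where $N$ is an $Sp_4$-homogeneous bundle whose weights $\nu$ lie in $\{(0,0),(\pm1,0),(0,\pm1)\}$.

We claim that $H^1(X_0,\Omega^2_{X_0}\otimes N)=0$. Pulling back to $Z$ does not change cohomology. On $Z$ the bundle is filtered by line bundles of weights $\nu-\beta_1-\beta_2$, where $\beta_1,\beta_2$ are distinct positive roots. The six values of $\rho-\beta_1-\beta_2$ are
$$(\pm1,0),\qquad(0,\pm1),\qquad(1,-2),\qquad(-1,2).$$
Adding $\nu$ to one of these never gives a point satisfying (6). This proves the claim.

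If $X\times M$ had $(\mathrm D_{\rm loc})$, Theorem B and Lemma 2 would give a pre-Lie class on $X_0$. This contradicts Corollary 6. ∎

### Part (b)

We use Borel's principle that non-toral elementary abelian subgroups detect torsion [Bo]. Cohomology has coefficients in $\mathbb F_2$ throughout this proof.

Let $K$ be the simply connected compact form of $G$, and view $X$ as a nonzero adjoint orbit in $\mathfrak k$. Suppose that $X\times M$ has $(\mathrm D_{\rm top})$, realized by a bundle $E$.

**Chern classes generate $H^*(X)$.** Let $\mathcal C\subset H^*(X)$ be the subring generated by the Chern classes of all complex vector bundles. The restriction of $E$ to $X\times X\times M\times\{\mathrm{pt}\}$ has top Chern class $[\Delta_X]\times[\mathrm{pt}]$.

Since $X$ has only even-dimensional cells, $K^0(X\times X\times M)=K^0(X)\otimes K^0(X\times M)$. Chern classes of sums, differences and tensor products are integral polynomials in those of the constituents. It follows that $[\Delta_X]\in\mathcal C\otimes H^*(X)$. But $[\Delta_X]=\sum x_i\otimes x_i^\vee$ for Poincaré dual bases, so $\mathcal C=H^*(X)$.

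**A consequence for fixed points.** By Pittie [Pi], $K^0(X)$ is generated by $K$-homogeneous bundles. Let $\Gamma$ be an elementary abelian 2-group acting on $X$ through $K$. Chern classes of homogeneous bundles extend equivariantly, so $H^*_\Gamma(X)\to H^*(X)$ is onto.

By Leray–Hirsch, $H^*_\Gamma(X)$ is then free of rank $\dim H^*(X)$ over the polynomial ring $H^*(B\Gamma)$. The localization theorem [AP, Ch. 3] says that this rank equals $\dim H^*(X^\Gamma)$. Thus

$$\dim H^*(X^\Gamma)=\dim H^*(X).\tag{10}$$

**A group violating (10).** The Dynkin diagram of $K$ contains a subdiagram of type $G_2$, $B_3$ or $D_4$. Let $\mathfrak t$ be a Cartan subalgebra of $\mathfrak k$, and let $\mathfrak s\subsetneq\mathfrak t$ be the common kernel of the simple roots in this subdiagram. The centralizer of $\mathfrak s$ in $\mathfrak k$ is $\mathfrak s\oplus\mathfrak m$, where $\mathfrak m$ is isomorphic to one of
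$$\mathfrak g_2\subset\mathfrak{so}(7)\subset\mathfrak{so}(8)=\Lambda^2\mathbb O .$$
Here $\mathbb O$ denotes the octonions. The inclusion $\mathfrak g_2\subset\mathfrak m$ integrates to a homomorphism from $G_2=\operatorname{Aut}\mathbb O$ to $K$.

Let $\Gamma\cong(\mathbb Z/2)^3\subset G_2$ be the group of automorphisms that act by signs on the standard basis of $\mathbb O$. It acts on the eight basis vectors through eight distinct characters. Hence $(\Lambda^2\mathbb O)^\Gamma=0$, and so $\mathfrak m^\Gamma=0$. It follows that $\mathfrak s$ is a Cartan subalgebra of the compact Lie algebra $\mathfrak k^\Gamma$.

The fixed set $X^\Gamma=X\cap\mathfrak k^\Gamma$ is a union of adjoint orbits of $\mathfrak k^\Gamma$. There are finitely many, since each meets the finite set $X\cap\mathfrak s$. By the Bruhat decomposition, the total Betti number of an adjoint orbit is the number of its points in a Cartan subalgebra. Therefore
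$$\dim H^*(X^\Gamma)=\#(X\cap\mathfrak s),\qquad\dim H^*(X)=\#(X\cap\mathfrak t).$$
The Weyl group orbit $X\cap\mathfrak t$ spans $\mathfrak t$, because $K$ is simple. So it is not contained in $\mathfrak s$, and this contradicts (10). ∎

### The equivalence

The implication (1)⇒(2) is trivial.

Assume (2), and write $X=\prod G_i/P_i$ with each $G_i$ simple. Apply (a) and (b) to each factor, absorbing the other factors into $M$. Each factor is then of type A or a projective space, which gives (3).

Property (D) is preserved by products. So for (3)⇒(1) it suffices to recall the known construction for $SL_N/P$ [Fu]. For flags $x=(x_i)$ and $y=(y_i)$, put
$$E_{(x,y)}=\operatorname{End}(\mathbb C^N)\big/\{\phi:\phi(x_i)\subset y_i\text{ for all }i\},$$
and let $s$ be the class of the identity. It vanishes exactly when $x=y$. There, its derivative in $y$ is minus the standard isomorphism $T_xX\cong\mathfrak{gl}_N/\mathfrak p_x$. ∎

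Theorem C(1) follows at once.

## 5. Affine varieties and complete intersections

From now on, $E_1=E|_{X\times\{x\}}$ and $E_2=E|_{\{x\}\times X}$ for a fixed point $x\in X$.

**Lemma 7.** *Let $X$ be a complex manifold of dimension $n\ge3$. Suppose there are maps $f_1,f_2:S^n\to X$ whose intersection matrix $(f_i\cdot f_j)$ is invertible modulo 2. Then $X$ does not have $(\mathrm D_{\rm top})$.*

*Proof.* Suppose that $(E,s)$ realizes $(\mathrm D_{\rm top})$. For maps $f,g:S^n\to X$ in general position, counting the zeros of $(f\times g)^*s$ gives
$$f\cdot g\equiv\int_{S^n\times S^n}c_n\big((f\times g)^*E\big)\pmod2 .$$
In reduced K-theory,
$$(f\times g)^*E=\mathrm{pr}_1^*f^*E_1+\mathrm{pr}_2^*g^*E_2+\xi,$$
where $\xi$ is pulled back from $S^n\wedge S^n=S^{2n}$. By Bott's integrality theorem, $c_n(\xi)$ is divisible by $(n-1)!$, which is even.

Thus $f\cdot g\equiv0$ if $n$ is odd. If $n$ is even, then
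$$f\cdot g\equiv\Big(\int_{S^n} f^*c_{n/2}(E_1)\Big)\Big(\int_{S^n} g^*c_{n/2}(E_2)\Big)\pmod 2.$$
In either case the matrix $(f_i\cdot f_j)$ has rank at most one modulo 2, a contradiction. ∎

**Proof of Theorem D.** The variety $A=\{z_0^3+z_1^2+\dots+z_n^2=1\}$ is the Milnor fibre of the $A_2$ singularity. We recall its vanishing cycles (cf. [Ph]).

As $z_0$ runs along a segment joining two cube roots of unity, the spheres $\{z_0\}\times\sqrt{1-z_0^3}\,S^{n-1}$ sweep out a totally real $n$-sphere in $A$. Its self-intersection is $\pm\chi(S^n)$, which is even. Two such segments with a common endpoint give two spheres meeting transversally in one point. So Lemma 7 applies. ∎

**Proof of Theorem C(2).** Linear spaces and quadrics are covered by Theorem A. Let $X\subset\mathbb P^{n+c}$ be any other smooth complete intersection, of multidegree $d_1\ge\dots\ge d_c\ge2$. Then $d_1\ge3$ or $c\ge2$.

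Put $q=z_1^2+\dots+z_n^2-1$. The variety $A$ is cut out transversally in $\mathbb C^{n+c}$ by $c$ equations of degrees at most $d_1,\dots,d_c$:

- If $d_1\ge3$, use $z_0^3+q$ and the coordinates $z_j$ with $j>n$.
- If $c\ge2$, use $z_0z_{n+1}+q$, $\ z_{n+1}-z_0^2$ and the coordinates $z_j$ with $j>n+1$.

A small general perturbation of these equations, among polynomials of degrees at most $d_1,\dots,d_c$, defines a smooth projective complete intersection of the given multidegree. By transversality, it contains a diffeomorphic copy of a neighbourhood of the two spheres in $A$.

Smooth complete intersections of the same dimension and multidegree are diffeomorphic. So Lemma 7 applies to $X$, and $X$ does not have (D). ∎

## 6. Fano manifolds of small dimension

Taking traces in Theorem B gives numerical constraints.

**Proposition 8.** *Let $X$ be a projective manifold of dimension $n$ with $H^q(X,\mathcal O)=0$ for $q>0$, and let $(E,s)$ realize (D). Put $p_k=k!\,\mathrm{ch}_k(E_1)$. Then the algebra $\bigoplus_kH^{k,k}(X)$ has a derivation $B$ of bidegree $(1,1)$ such that*

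$$Bp_k=k\,p_{k+1},\qquad B\phi=\big(c_1(E_1)-c_1(E_2)\big)\phi\quad\text{for }\phi\in H^{n-1,n-1}(X).\tag{11}$$

*Proof.* We multiply $\Omega^p$-valued $(0,q)$-forms by wedging the holomorphic and antiholomorphic parts separately. On $\bigoplus H^k(\Omega^k)$ this is the usual product after a rescaling in each degree. We choose the rescaling so that $\operatorname{tr}F^k=k!\,\mathrm{ch}_k$ for Atiyah classes $F$.

Let $a$ be the class constructed in the proof of Theorem B. Define $\mathsf L,\mathsf R\in H^1(\Omega\otimes\mathcal End\,T)$ by
$$\mathsf L(u)v=a(u,v)=\mathsf R(v)u .$$
Write the Atiyah class of $E$ as $F_1+F_2$, according to $\Omega_{X\times X}=\mathrm{pr}_1^*\Omega\oplus\mathrm{pr}_2^*\Omega$. By definition $F_2|_\Delta=\mathsf L$. Since $E|_\Delta\cong T$, equation (1) gives $F_1|_\Delta=\alpha-\mathsf L=\mathsf R$.

By the Künneth formula, the class $\operatorname{tr}F_1^k\in H^k(X\times X,\mathrm{pr}_1^*\Omega^k)$ is pulled back from the first factor. Its restrictions to $\Delta$ and to $X\times\{x\}$ therefore agree. Hence $\operatorname{tr}\mathsf R^k=p_k$. In the same way, $\operatorname{tr}\mathsf L=c_1(E_2)$.

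In local coordinates write $a(\partial_i,\partial_j)=\sum_ka_{ij}^k\partial_k$, and put $a^k=\sum_{i,j}a^k_{ij}\,dz^i\wedge dz^j$. Define
$$B\phi=\sum_k(\phi\,\llcorner\,\partial_k)\,a^k,$$
where $\llcorner$ is contraction from the right. This is a derivation of $\bigoplus H^k(\Omega^k)$ and of $\bigoplus H^k(\Omega^k\otimes\mathcal End\,T)$, and it commutes with the trace.

Viewed as an identity of endomorphisms acting on $u$, the equation $J_a=0$ is
$$\mathsf R(a(v,w))+\mathsf L(v)\mathsf R(w)+\mathsf R(w)\mathsf R(v)+\mathsf R(w)\mathsf L(v)=0 .$$
Put $v=\partial_i$ and $w=\partial_j$, multiply by $dz^i\wedge dz^j$, and sum. This gives
$$B\mathsf R=\mathsf R^2+\mathsf R\mathsf L-\mathsf L\mathsf R .$$
Hence $B\operatorname{tr}\mathsf R^k=k\operatorname{tr}\mathsf R^{k+1}$.

Finally, if $\phi$ has holomorphic degree $n-1$, then $\phi\,a^k=0$ for degree reasons. Contracting with $\partial_k$ and summing gives $B\phi+\phi\,(\operatorname{tr}\mathsf L-\operatorname{tr}\mathsf R)=0$. ∎

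**Proof of Theorem C(3).** In dimensions 1 and 2, $X$ is a projective space. Let $n=3$ or $4$, and suppose that $X$ has (D). Let $h$ be the ample generator of $\operatorname{Pic}X$, and write $d=h^n$ and $c_1(X)=rh$.

We use the following results of Kobayashi–Ochiai, Fujita, Iskovskikh, Wilson and Mukai on Fano manifolds of Picard number one (see [IP]).

- If $r\ge n$, then $X$ is a projective space or a quadric.
- If $r=n-1$, then $d\le5$.
- If $n=4$ and $r=2$, then $d\le22$.

By Theorem A, it suffices to exclude $r<n$.

Write $c_1(E_i)=l_ih$. Then $l_1+l_2=r$, because $E|_\Delta\cong T$. Put $l=l_1$, $\delta=l_1-l_2$ and $q=Bh$. By (11),
$$p_1=lh,\qquad p_2=lq,\qquad2p_3=l\,Bq .$$
Also $c_n(E_1)=1$, since the restriction of $s$ to $X\times\{x\}$ has a single simple zero.

*Dimension 3.* Applying (11) to $h^2$ and to $q$ gives $hq=\delta d/2$ and $Bq=\delta^2d/2$. Newton's identity gives
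$$6=p_1^3-3p_1p_2+2p_3=d\,l\,(l-\delta)(l-\delta/2).$$
Equivalently, $d\,l_1l_2\,r=12$. Hence $l_1,l_2\ge1$ and $r\ge2$. If $r=2$, then $d=6$, which contradicts $d\le5$.

*Dimension 4.* The line bundles $\det E_i^*$ have no cohomology [PSP, §2.2]. On a Fano fourfold, $\mathcal O(h)$ has a nonzero section [Kw, §5]. Hence $l_1,l_2\ge1$.

Applying (11) to $h^3$ gives $h^2q=\delta d/3$. Since $q=p_2/l$ is real and $b_6(X)=1$, the class $q_0=q-\frac\delta3h^2$ is real and primitive of type $(2,2)$. By the Hodge–Riemann relations, $e=q_0^2\ge0$.

We have $q^2=\frac19\delta^2d+e$. Applying (11) to $hq$ and to $p_3$ gives
$$h\,Bq=\tfrac29\delta^2d-e,\qquad 6p_4=l\delta\;h\,Bq .$$
Newton's identity now gives
$$\begin{aligned}24&=p_1^4-6p_1^2p_2+3p_2^2+8p_1p_3-6p_4\\&=l_1l_2\Big(\tfrac d9(2l_1+l_2)(l_1+2l_2)-e\Big).\end{aligned}$$
Consequently
$$d\,l_1l_2(2l_1+l_2)(l_1+2l_2)\ge216 .$$
For $r=2$ this gives $d\ge24$, and for $r=3$ it gives $d\ge6$. Both contradict the bounds above. ∎

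Theorem C suggests that Grassmannians are the only Fano manifolds of Picard number one with (D), in every dimension. We do not prove this in general.
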